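\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ci}{\tilde\chi}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\sa}{\mathfrak a}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}

\title[A bilinear Carleson theorem]{A Bilinear Carleson Theorem and a Rubio de Francia Inequality for Arbitrary Strips}
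\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bilinear Hilbert transform, Carleson operator, orthogonality, Gowers norms}
\subjclass{42B20, 42B25}

\begin{document}
\begin{abstract}
We prove that the bilinear Carleson operator
\[
(f,g)\mapsto\sup_{N\in\R}\Big|\,\mathrm{p.v.}\int_\R f(x+t)\,g(x-t)\,e^{iNt}\,\frac{dt}t\Big|
\]
maps $L^p\times L^q$ into $L^s$ whenever $2<p,q\le\infty$ and $\frac1p+\frac1q=\frac1s>0$. More precisely, we bound the $r$-variation in $N$ for $r\ge C_0s$, where $C_0$ is an absolute constant. For these $r$, this gives the bilinear Rubio de Francia inequality for arbitrary disjoint frequency strips, with sharp cutoffs.
\end{abstract}
\maketitle

\section{Introduction}

Let $S_\omega$ be the Fourier projection onto an interval $\omega\subset\R$. Rubio de Francia \cite{RF} showed that for disjoint intervals $\omega_k$, and $r\ge2$, the operator $f\mapsto(\sum_k|S_{\omega_k}f|^r)^{1/r}$ is bounded on $L^p$ for $r'<p<\infty$. The Carleson--Hunt theorem \cite{Ca,Hu} bounds $\sup_\omega|S_\omega f|$, where the interval may depend on the point. For $r>2$ the two results merge into one. Put
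\[
V_rf(x):=\sup\Big(\sum_k|S_{\omega_k}f(x)|^r\Big)^{1/r},
\]
the supremum being over finite families of disjoint intervals.

\begin{theorem}[Oberlin, Seeger, Tao, Thiele, Wright \cite{OSTTW}]\label{thm:osttw}
If $r>2$ and $r'<p<\infty$, then $\|V_rf\|_p\lesssim\|f\|_p$.
\end{theorem}

The bilinear counterpart of $S_\omega$ is the projection onto a strip,
\[
\Pi_\omega(f,g)(x):=\int_{\R^2}\hat f(\xi)\hat g(\eta)\one_\omega(\xi-\eta)e^{2\pi ix(\xi+\eta)}\,d\xi\,d\eta .
\]
It is a combination of two modulated bilinear Hilbert transforms, and so is bounded by the theorem of Lacey and Thiele \cite{LT}. The two linear theorems lead to the operators
\[
LP_r(f,g):=\Big(\sum_k|\Pi_{\omega_k}(f,g)|^r\Big)^{1/r},\qquad
BC(f,g)(x):=\sup_{N}\Big|\,\mathrm{p.v.}\int f(x+t)g(x-t)e^{iNt}\frac{dt}t\Big|.
\]
We recall what is known about them.

For intervals of equal length, $LP_2$ was treated by Lacey \cite{La} with smooth cutoffs and by Bernicot \cite{B1} with sharp ones. Benea and Bernicot \cite{BB} proved an $\ell^r$ inequality, $r>2$, for smooth projections onto arbitrary disjoint squares, as a step towards arbitrary strips. Bernicot and Vitturi \cite{BV} extended it to sharp projections onto dyadic rectangles, which factor into linear projections. For arbitrary strips, Bernicot \cite{B2} recently bounded the smooth square function, with the loss of an arbitrarily small power of the number of strips. The case of sharp cutoffs is left open there.

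Benea, Bernicot, Lie and Vitturi \cite{BBLV} bounded the variant of $BC$ with phase $Nt^a$, $a\notin\{1,2\}$; see also \cite{BHL,BBL}. These results use the curvature of the phase, and exclude the resonant case $a=1$. Bounds for the related triangular and trilinear Hilbert transforms have been announced in \cite{O1,O2}; we do not use them.

In this paper we study the operator
\[
\mathcal V_r(f,g)(x):=\sup\Big(\sum_k|\Pi_{\omega_k}(f,g)(x)|^r\Big)^{1/r},
\]
where the supremum is again over finite families of disjoint intervals. It dominates $LP_r$ and, up to a constant, $BC$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. If $2<p,q\le\infty$, $\frac1p+\frac1q=\frac1s>0$ and $C_0s\le r\le\infty$, then for all Schwartz functions $f,g$,
\[
\|\mathcal V_r(f,g)\|_s\lesssim_{p,q}\|f\|_p\|g\|_q .
\]
In particular $BC$ maps $L^p\times L^q$ into $L^s$. So does $LP_r$, uniformly over all families of disjoint intervals.
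\end{theorem}

We make some comments on the statement.
\begin{enumerate}
\item[a)] It contains the Carleson--Hunt theorem for $p>2$ (let $g\to1$) and the Lacey--Thiele theorem for $p,q>2$. It gives no new proof of either, since we use refinements of both.
\item[b)] Besides linear modulations, $\mathcal V_r$ is invariant under $(f,g)\mapsto(e^{iax^2}f,e^{-iax^2}g)$. Bracket quadratics such as $\alpha x\lfloor\theta x\rfloor$ give partial symmetries of the same kind. This is why quadratic Fourier analysis enters the proof.
\item[c)] Our constant $C_0$ is large. We do not reach $r$ close to $2$, as in Theorem \ref{thm:osttw}, and we do not treat $p\le2$ or $q\le2$.
\end{enumerate}

Theorem \ref{thm:main} reduces to a power gain for averages over $m$ strips.

\begin{proposition}\label{prop:main}
There is an absolute $c_0>0$ such that, for $p,q,s$ as above and $m\ge1$,
\[
\Big\|\sup_{\omega_1,\dots,\omega_m\ \mathrm{disjoint}}\ \frac1m\sum_{k=1}^m|\Pi_{\omega_k}(f,g)|\Big\|_s\lesssim_{p,q}m^{-c_0/s}\|f\|_p\|g\|_q .
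\]
\end{proposition}

As in the work of Fefferman \cite{Fe} and Lie \cite{Lie}, we decompose the linearizing function $N(x)$. For each $\delta$ we approximate it by a function made of quasipolynomially many pieces. On each piece, the operator is a superposition of bilinear Hilbert transforms conjugated by bracket quadratic phases. The difference of two successive approximations gains a power of $\delta$ at each scale, and the difficulty is to keep this gain after summing over scales. We show that the output of the large scales consists, up to a small error, of quadratic phases times functions with low-dimensional spectrum. The output of the small scales is almost orthogonal to all such functions. A Cotlar--Stein bisection then leaves only ranges of scales on which nothing changes, and these behave like a single scale.

Three results are used as black boxes: Theorem \ref{thm:osttw} with $(r,p)=(3,2)$, the inverse theorem for the $U^3$ norm (Theorem \ref{thm:lss}), and the energy estimate for wave packets (Theorem \ref{thm:dt}). Inverse theorems were brought to multilinear Hilbert transforms by Tao \cite{Tao}. We also borrow ideas from Chang's lemma \cite{Ch}, the multi-frequency Calder\'on--Zygmund decomposition \cite{NOT}, stable lotteries in voting theory \cite{CJMW,JMW}, and localization and sparse domination \cite{BM,DO,CDO}.

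Section \ref{sec:model} introduces the model operator and the approximations of $N(x)$. Section \ref{sec:size} contains the size and energy estimates and two decomposition lemmas. They are used in Section \ref{sec:generic} to prove a generic estimate for the difference of two approximations. Section \ref{sec:local} derives local bounds, Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Section \ref{sec:appl} gives an application to rough symbols.

\section{The Model Operator and the Organization of the Frequencies}\label{sec:model}

Throughout, $e(x)=e^{2\pi ix}$, $e_\xi(x)=e(\xi x)$, and
\[
y=x+t,\qquad z=x-t.
\]
The letters $C,c$ denote positive absolute constants, and $\delta>0$ is small. We write $M$ for the Hardy--Littlewood maximal operator and $M_pf=(M|f|^p)^{1/p}$. Suprema over frequencies can be restricted to rational values, so they can be linearized measurably. For an interval $I$ with center $c_I$, let $\E_I$ be the average over $I$, and
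\[
\ci_I(x)=\Big(1+\frac{\dist(x,I)}{|I|}\Big)^{-10},\qquad \av f{I,p}=\Big(\frac1{|I|}\int|f|^p\ci_I\Big)^{1/p}.
\]

\begin{definition}
A \emph{region} $\cR$ is a finite set of dyadic intervals, all contained in one member $I_\cR$ (the \emph{top}), such that every dyadic interval between a member and the top is a member. Its \emph{leaves} are the maximal dyadic subintervals of $I_\cR$ not in $\cR$; they partition $I_\cR$. We put $\av f{\cR,p}=\max_{I\in\cR}\av f{I,p}$. For $I\in\cR$, let $Y_I$ be the union of the members of length $|I|$, and $d_I=\dist(I,\R\setminus Y_I)/|I|$.
\end{definition}

A sequence $\gamma_I\ge0$ has \emph{Carleson constant} $A$ if $\sum_{I\subset J}\gamma_I|I|\le A|J|$ for all dyadic $J$. In that case, by the Carleson embedding theorem,
\begin{equation}\label{eq:carl}
\sum_I\gamma_I|I|\av f{I,3/2}\av g{I,3/2}\lesssim A\|f\|_2\|g\|_2 .
\end{equation}
On any region, $(1+d_I)^{-2}$ has Carleson constant $O(1)$. Indeed, for $I\subset J\in\cR$, the nearest boundary point of $Y_I\cap J$ is an endpoint of $J$ or of a leaf in $J$ of length at least $|I|$. The endpoints of an interval $J'$ contribute $O(|J'|)$ in this way.

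\begin{lemma}\label{lem:sum}
Let $\cR$ be a region and let $f_j$ be two or three functions. Suppose that numbers $a_I$ satisfy $|\sum_{I\in\cR'}a_I|\le|I_{\cR'}|\prod_j\av{f_j}{\cR',p_j}$ for every region $\cR'\subset\cR$. Then $|\sum_{I\in\cR}a_I|\lesssim\int_{I_\cR}\prod_jM_{p_j}f_j$.
\end{lemma}
\begin{proof}
For $I\subset J$ we have $\ci_I/|I|\lesssim\ci_J/|J|$ off $3J$. With the maximal theorem this gives
\begin{equation}\label{eq:weak}
\Big|\bigcup\{I\subset J:\av f{I,1}>\lambda\}\Big|\lesssim\lambda^{-1}\int|f|\ci_J .
\end{equation}
So the maximal $I\in\cR$ with $\av{f_j}{I,p_j}>C\av{f_j}{I_\cR,p_j}$ for some $j$ cover at most half of $I_\cR$. The intervals not contained in them form a region. Its contribution is controlled by the integral of $\prod_jM_{p_j}f_j$ over the uncovered part. Now iterate.
\end{proof}
We will use this together with $\|M_{2-\varepsilon}f\|_2\lesssim\varepsilon^{-1}\|f\|_2$.

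Fix an even $\varphi\neq0$ with $|\varphi^{(j)}(x)|\lesssim_je^{-\sqrt{|x|}}$, such that $\hat\varphi\ge0$ is supported in a sufficiently small neighborhood of $0$. Let $\varphi_{u,v}(x)=\varphi((x-u)/v)$. The model kernels are
\[
k_I(x,t)=c_*\int_{|I|/2}^{|I|}\int_I\varphi_{u,v}(y)\varphi_{u,v}(z)\varphi_{u,v}(x)\sin\Big(\frac{\pi t}{2v}\Big)\frac{du\,dv}{v^3}.
\]
For a scale $\ell\in2^\Z$, the sum $\sum_{|I|=\ell}k_I$ equals $\psi_\ell(t)=\ell^{-1}\psi(t/\ell)$, with $\psi$ an odd Schwartz function. We choose $c_*\in\mathbb C$ so that
\begin{equation}\label{eq:theta}
\sum_{\ell'\le\ell}\hat\psi_{\ell'}(\tau)=\Theta(\ell\tau),\qquad\text{with $\Theta$ smooth and }\Theta(\tau)=\operatorname{sgn}\tau\text{ for }|\tau|\ge1 .
\end{equation}

\subsection{Quadratic phases and pieces}
\begin{definition}
A \emph{quadratic phase of rank $d$} is a function
\begin{equation}\label{eq:phase}
\phi_a(z)=e\big(Q(z,\lfloor\theta z+a\rfloor)\big),\qquad\theta,a\in\R^d,
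\end{equation}
where $Q$ is a real polynomial of degree at most $2$ on $\R^{1+d}$. A \emph{$d$-piece} $(E,n)$ is a set $E\subset\R$ with a function $n:E\to\R$ such that
\begin{equation}\label{eq:piece}
e(-n(x)t)=\sum_{i\ge1}c_i(x)\phi^i(y)\tilde\phi^i(z)\qquad(x\in E,\ t\in\R).
\end{equation}
Here $\phi^i,\tilde\phi^i$ are quadratic phases of rank at most $d$, $\sum_i\|c_i\|_\infty\le10$, and $\sum_{i>\epsilon^{-d}}\|c_i\|_\infty\le\epsilon$ for $0<\epsilon<1/2$.
\end{definition}
Quadratic phases are preserved by conjugation, affine changes of variable and products (ranks add). If $(E,n)$ is a piece, so is $(E,\beta\pm n)$ for $\beta\in\R$.

On an interval of length at most $20$ we may assume that all $|\theta_i|\ge1/100$. Indeed, a slower bracket has at most one jump there, and can be expressed through $\lfloor(z-z_0)/100\rfloor$. The set where $\dist(\theta_iz+a_i,\Z)\le\epsilon$ then has measure $O(\epsilon)$ in that interval. We will also use the identity
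\begin{equation}\label{eq:polar}
Q(z,\mathbf m)-Q(z-2x,\mathbf m-\mathbf M)=\alpha(x,\mathbf M)z+\kappa(x,\mathbf M)\cdot\mathbf m+\gamma_0(x,\mathbf M),
\end{equation}
in which $\alpha$ and $\kappa$ are linear. Note that $z-2x=-y$.

The next theorem is the quadratic case of \cite[Theorem 1.2]{LSS}; this case goes back to \cite{GT,Sa}.

\begin{theorem}\label{thm:lss}
If $|g|\le1$ and $\|g\|_{U^3[N]}\ge\delta$, then $|\E_{n\in[N]}g(n)\overline{F(\mathbf g(n)\Gamma)}|\ge e^{-d}$ with $d=\log^C(1/\delta)$. Here $\mathbf g$ is a polynomial sequence on a nilmanifold $G/\Gamma$ of degree $2$, dimension at most $d$ and complexity at most $e^d$, and $F$ has Lipschitz norm at most $e^d$.
\end{theorem}

Let $W(f,g)(x,\xi)=\int f(y)g(z)e(-\xi t)\,dt$.

\begin{proposition}\label{prop:inverse}
Let $E$ be a subset of an interval $I$, and let $f$ be supported in an interval of length $3|I|$. Suppose that $\int_E|W(f,g)(x,N(x))|\,dx>\delta|I|\|f\|_2\|g\|_2$. Then, with $d=\log^C(1/\delta)$, there is a $d$-piece $(E',n)$ such that $E'\subset E$, $|E'|\ge e^{-d}|I|$ and $|N-n|\le1/|I|$ on $E'$.
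\end{proposition}
\begin{proof}
Take $I=[0,1]$. Opposite translations of $f$ and $g$ preserve $|W|$, so we may assume that both are supported in $[-5,5]$. Normalizing in $L^2$, truncating at height $C/\delta$ and replacing $\delta$ by $c\delta^3$, we may assume that $|f|,|g|\le1$ and that the integral exceeds $\delta$.

For a suitable $|h|\le\one_E$, the integral is $\int hW(f,g)(x,N(x))dx=\int gg_0$, where $g_0(z)=\int h(x)f(2x-z)e(-N(x)(x-z))dx$. Hence $\|g_0\|_2\gtrsim\delta$. For any $g$ supported in $[-7,7]$, expanding the square and using Plancherel's theorem gives
\[
\int_I|W(f,g)(x,N(x))|^2dx\lesssim\int\big\|\big(g(\cdot-w)\bar g\big)^{\wedge}\big\|_\infty dw\lesssim\|g\|_{U^3(\R)}^2 .
\]
Taking $g=\bar g_0$, we find $\|g_0\|_{U^3}\gtrsim\delta^2$. Approximate $g_0$ by a step function on a very fine grid, and rescale the grid to $\Z$. By the Gowers--Cauchy--Schwarz inequality the discrete $U^3$ norm is also $\gtrsim\delta^2$, so Theorem \ref{thm:lss} applies.

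In Mal'cev coordinates $\Gamma$ is the integer lattice, and the group law is $(U,V)(U',V')=(U+U',V+V'+B(U,U'))$ with $B$ bilinear. Also $\mathbf g(n)=(U(n),V(n))$, with $U(n)=U_0+\vartheta n$ and $V$ quadratic. For $n=\lfloor z\rfloor$ and $\mathbf m=\lfloor\vartheta\rfloor n+\lfloor\{\vartheta\}z+U_0\rfloor$, the coset $\mathbf g(n)\Gamma$ is represented by
\[
\big(U(n)-\mathbf m,\ V(n)-B(U(n),\mathbf m)\big),\qquad |U(n)-\mathbf m|_\infty\le1 .
\]
Cut $F$ off smoothly in the first variable, approximate it by a trigonometric polynomial, and pigeonhole. Each character gives a quadratic phase in $z$. After scaling back, we obtain $\phi_{a_0}$ as in \eqref{eq:phase}, of rank $d\le\log^C(1/\delta)$, with $|\int g_0\phi_{a_0}|\ge2\delta_1$, where $\delta_1=\exp(-\log^C(1/\delta))$. We take all $|\theta_i|\ge1/100$. Thus $|W(f,\phi_{a_0})(x,N(x))|\ge\delta_1$ on a subset of $E$ of measure $\gtrsim\delta_1$.

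Let $R=\lceil Cd/\delta_1\rceil$ and $\mathbf M(x)=\lfloor2\theta x\rfloor$. On a further subset, of relative measure at least $R^{-2d}$,
\[
\{2\theta x\}\in a_*+[0,1/R)^d,\qquad\{\kappa(x,\mathbf M(x))\}=\kappa_*+\epsilon(x),\quad\epsilon(x)\in[0,1/R)^d,
\]
with $a_*,\kappa_*$ constant. Let $G_a$ be the set of $z$ for which all coordinates of $\{\theta z+a\}$ are at least $1/R$. For $z\in G_a$ we have $\lfloor-\theta y+a+a_*\rfloor=\lfloor\theta z+a\rfloor-\mathbf M(x)$. So \eqref{eq:polar} gives, with $n_1(x)=\alpha(x,\mathbf M(x))+\epsilon(x)\cdot\theta$ and $|c_a|=1$,
\begin{equation}\label{eq:conj}
e(-n_1(x)t)=c_a(x)\,\overline{\phi_{a+a_*}(-y)}\,\phi_a(z)\,e(-\kappa_*\cdot\lfloor\theta z+a\rfloor)\,e(\epsilon(x)\cdot\{\theta z+a\}),\qquad z\in G_a.
\end{equation}
Multiply by $\one_{G_a}(z)$ and average over $a\in\{0,\frac1R,\dots,\frac{R-1}R\}^d$. The average of $\one_{G_a}(z)$ is exactly $(1-1/R)^d$. Moreover
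\[
\one_{G_a}(z)=\prod_i\tfrac12\Big(1+e\big(\tfrac12\lfloor\theta_iz+a_i\rfloor-\tfrac12\lfloor\theta_iz+a_i-\tfrac1R\rfloor\big)\Big).
\]
On $[0,1]$ we can write $e(\epsilon_iw)=\sum_kb_k(\epsilon_i)e(kw/2)$ with $|b_k-\one_{k=0}|\lesssim R^{-1}(1+|k|)^{-2}$. Inserting these expansions shows that $n_1$ defines a $Cd\log R$-piece.

Finally, \eqref{eq:conj} with $a=a_0$ gives $|W(f,\phi_{a_0})(x,N(x))|=|\widehat{f\phi}(N(x)+n_1(x))|+O(d/R)$, for a unimodular $\phi$ independent of $x$. The set $\{|\widehat{f\phi}|\ge\delta_1/2\}$ is covered by $O(\delta_1^{-2})$ unit intervals. One more pigeonholing gives the result with $n=\beta-n_1$.
\end{proof}

\subsection{Structured approximations}
Let $I_0=[0,1)$ and $X=3I_0\times\{1,\dots,m\}$, with normalized counting measure on the second factor. We denote a point of $X$ and its real coordinate by the same letter $x$. Only the case $m=1$ is needed to bound $BC$.

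\begin{definition}
A pair $(n,b)$ of functions on $X$ is \emph{structured of complexity $L$} if $X$ has a finite partition into sets $E_P\subset I_P\times\{i_P\}$ with these properties. Each $(E_P,n)$ is an $L$-piece, $I_P$ is dyadic, and $b=|I_P|$ on $E_P$. The indexed family $(I_P)$ is a union of at most $e^L$ families of disjoint intervals.

An interval-valued function $\omega$ is \emph{$\delta$-uniform} on $E\subset X$ if
\begin{equation}\label{eq:unif}
\int_{\{x\in E\,:\ x\in I,\ |\omega(x)|\ge\delta/|I|\}}\ \sup_{\dist(\xi,\omega(x))\le1/|I|}|W(f,g)(x,\xi)|\,dx\le\delta|I|\|f\|_2\|g\|_2
\end{equation}
for all dyadic $I$ with $|I|\le1$, all $g$, and all $f$ supported in an interval of length $3|I|$.
\end{definition}
By modulating $f$, the margin $1/|I|$ can be replaced by $C/|I|$ at the cost of a constant. Hence a union of three $\delta$-uniform intervals, if it is an interval, is $C\delta$-uniform.

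\begin{proposition}\label{prop:approx}
Let $m=1$ and let $N:X\to\R$ be bounded. For each small $\delta\in2^\Z$ there are a structured pair $(n_\delta,b_\delta)$ of complexity $\log^C(1/\delta)$ and a set $\cE_\delta$ of measure at most $\delta$, such that $\varrho_\delta:=|N-n_\delta|+1/b_\delta$ satisfies $\varrho_{\delta/2}\le\varrho_\delta$, and $[N-\varrho_\delta,N+\varrho_\delta]$ is $\delta$-uniform on $X\setminus\cE_\delta$.
\end{proposition}
\begin{proof}
Let $d$ be as in Proposition \ref{prop:inverse}, and fix an integer $\varrho_*\ge1+\sup|N|$. A \emph{candidate} is a finite family of disjoint dyadic intervals $I$, each carrying a $d$-piece $(E_I,n_I)$ with $E_I\subset I$. Its \emph{score} $\mathsf s$ is $\min(|N-n_I|+1/|I|,\varrho_*)$ on $E_I$ and $\varrho_*$ elsewhere, rounded up to a multiple of $\delta/16$.

We claim that for each integer $k\ge2$ there are $O(k\log k)$ candidates whose minimal score $\mathsf s_*$ satisfies
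\begin{equation}\label{eq:stable}
|\{\mathsf s<\mathsf s_*\}|\lesssim1/k\quad\text{for every score }\mathsf s.
\end{equation}
The argument is that of \cite{CJMW,JMW}. To a finitely supported lottery on $k$-tuples of candidates, associate the functions $\pi_a(x)=\mathbb P(\text{minimal score at }x>a)$, where $a$ runs over the finitely many possible values. The vectors $(\pi_a)_a$ form a bounded convex set in a Hilbert space, whose closure is weakly compact. If $\mathsf s$ is drawn from any finitely supported distribution, then $k$ independent draws from the same distribution give $\E\int\pi_{\mathsf s(x)}(x)dx\le3/(k+1)$, by symmetry. By the minimax theorem, one lottery satisfies $\int\pi_{\mathsf s(x)}(x)dx\le4/k$ for all $\mathsf s$. Let $a(x)$ be the least value with $\pi_a(x)\le1/2$. Then $|\{\mathsf s<a\}|\le8/k$ for all $\mathsf s$. For some outcome of $\lceil\log_2k\rceil$ independent draws of this lottery, $\mathsf s_*\le a$ outside a set of measure $3/k$. This proves \eqref{eq:stable}.

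Take $k=\lceil C\delta^{-3}e^d\rceil$. Add the candidates chosen for larger $\delta$, and the candidate with $n=0$ on unit intervals. At each $x$ select the piece minimizing $|N-n_I|+1/|I|$. This defines $(n_\delta,b_\delta)$, and $\varrho_\delta\le\mathsf s_*$. Let $\cE_\delta$ be the union of the maximal $I$ for which \eqref{eq:unif} fails with $E=X$.

For each such $I$, Proposition \ref{prop:inverse} gives a piece of measure at least $e^{-d}|I|$ on which $2\varrho_\delta\ge\delta/|I|$ and $|N-n|\le\varrho_\delta+2/|I|$. Adding to $n$ one of $O(1/\delta)$ multiples of $\delta/(8|I|)$, we obtain $|N-n|\le\varrho_\delta-\delta/(4|I|)$ on a subset of measure $\gtrsim\delta e^{-d}|I|$. Attach this piece to the ancestor of $I$ of length $16|I|/\delta$. Keep only the maximal ancestors, with one piece each. This is a candidate whose score is less than $\varrho_\delta$ on a set of measure $\gtrsim\delta^2e^{-d}|\cE_\delta|$. Now \eqref{eq:stable} gives $|\cE_\delta|\le\delta$.
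\end{proof}

\section{Sizes and Energies}\label{sec:size}

Let $\mathcal Ff(u,\xi,v)=v^{-1}\int f\varphi_{u,v}e_{-\xi}$. We say that $(u,\xi,v)$ lies \emph{over} $I$ if $u\in I$ and $|I|/2<v\le|I|$. Fourier inversion gives
\begin{equation}\label{eq:packets}
\Big|\iint f(y)g(z)h(x)k_I(x,t)\,dx\,dt\Big|\lesssim\sum_\pm\int_{\text{over }I}|F_1F_2F_3|\,du\,d\xi\,dv,
\end{equation}
where $F_1=\mathcal Ff(u,\xi-\beta_1/v,v)$, $F_2=\mathcal Fg(u,\xi-\beta_2/v,v)$, $F_3=\mathcal Fh(u,-2\xi,v)$, and $(\beta_1,\beta_2,\beta_3)=\pm(\frac18,-\frac18,0)$.

\begin{definition}
The \emph{tent} $T$ with dyadic top $I_T$ and frequency $\xi_T$ is $\{u\in I_T,\ v\le|I_T|,\ |\xi-\xi_T|\le1/v\}$. Let $T^j$ be its part where $|v(\xi-\xi_T)-\beta_j|\ge1/32$. For a set $Z$,
\[
\size_Z(F_j)=\sup_Z|F_j|+\sup_T\Big(\frac1{|I_T|}\int_{Z\cap T^j}|F_j|^2\Big)^{1/2}.
\]
\end{definition}
The three sets $T\setminus T^j$ are disjoint, so $\int_{Z\cap T}|F_1F_2F_3|\lesssim|I_T|\prod_j\size_Z(F_j)$. The following is the energy estimate of Lacey and Thiele, in the form of the weak $L^2$ bound of \cite[Theorem 5.1]{DT}.

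\begin{theorem}\label{thm:dt}
For each $\lambda>0$ there are tents with $\sum|I_T|\lesssim\lambda^{-2}\|f\|_2^2$ outside which $F_1$ has size at most $\lambda$. The same holds for $g,F_2$ and for $h,F_3$.
\end{theorem}

A \emph{bump at $I$} is a function with $|\phi_I(x)|+|I||\phi_I'(x)|\lesssim|I|^{-1}\exp(-\sqrt{\dist(x,I)/|I|})$.

\begin{lemma}\label{lem:size}
Let $\cR$ be a region and let $\phi_I$ be bumps of mean zero.
\begin{enumerate}
\item[(a)] Let $w$ take values in a Hilbert space, with $\|\int_{J'}w\|\le a_J|J|$ for all subintervals $J'$ of each leaf $J$. Then $\sum_{I\in\cR}|I|\,\|\int_{Y_I}w\phi_I\|^2\lesssim\sum_Ja_J^2|J|$.
\item[(b)] Suppose $|\int_Jw|\le|I|$ for all intervals $J\subset I\in\cR$. Let $\cR^\circ$ be the set of $I\in\cR$ such that $|\int_Jw|\le e^{D^{1/3}}|I|$ for all $D\ge1$ and intervals $J\subset DI$. Then $\sum_{I\in\cR^\circ}|I||\int w\phi_I|^2\lesssim|I_\cR|$. Also $|\int w\phi|\lesssim1$ for every bump $\phi$ at $I\in\cR^\circ$.
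\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $w_0=\sum_J\one_J\E_Jw$. Almost orthogonality gives $\sum|I|\|\int w_0\phi_I\|^2\lesssim\|w_0\|_2^2$. The part of this integral outside $Y_I$ is $O((1+d_I)^{-1}\av{w_0}{I,1})$, which \eqref{eq:carl} controls. Integration by parts on each leaf gives
\[
\Big\|\int_{Y_I}(w-w_0)\phi_I\Big\|\lesssim\sum_{|J|<|I|}a_J\frac{|J|}{|I|^2}\int_J\ci_I .
\]
By Cauchy--Schwarz, $|I|$ times the square of this is $\lesssim\sum_{|J|<|I|}a_J^2(|J|/|I|)^2\int_J\ci_I$. Now sum over $I$.

(b) Integrate by parts on each dyadic interval of length $|I|$. This gives the last assertion, and bounds the integral outside $Y_I$ by $O((1+d_I)^{-1})$. Then apply (a).
\end{proof}

On a tent $T$, the value $F_3$ is the integral of $he_{2\xi_T}$ against a bump, which has mean zero on $T^3$. So (b), applied to $w=he_{2\xi_T}$, bounds the size of $F_3$; similarly for $F_1,F_2$. In particular the sizes over a region $\cR$ are controlled by $\av f{\cR,1}$, $\av g{\cR,1}$ and $\av h{\cR,1}$.

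\begin{proposition}\label{prop:bht}
Let $Z$ lie over a region $\cR$. If $|h|\le1$, $\size_Z(F_3)\le\sigma$ and $0<\varepsilon\le1/10$, then
\[
\int_Z|F_1F_2F_3|\lesssim\sigma^{1-2\varepsilon}\log^C(2+1/\sigma)\,|I_\cR|\,\av f{\cR,2-\varepsilon}\av g{\cR,2-\varepsilon}.
\]
\end{proposition}
\begin{proof}
Let $p=2-\varepsilon$, normalize both averages to $1$, and let $0<\lambda\le1$. Over $\cR$, the part of $f$ where $|f|>\lambda^{-1/(p-1)}$ has size $O(\lambda)$. By the decay of $\varphi$, so does the part outside $C\log^2(2/\lambda)I_\cR$. Apply Theorem \ref{thm:dt} to the rest. We reduce the size of $F_1$ to $O(\lambda)$ by removing tents of total length $O(\lambda^{-p'}\log^C(2/\lambda)|I_\cR|)$. The same holds for $g$, and for $h$ with $2$ in place of $p'$.

So for $k\ge1$, outside tents of total length $O(k^C2^k|I_\cR|)$, the three sizes on $Z$ are $O(2^{-k/p'})$, $O(2^{-k/p'})$ and $O(\min(\sigma,2^{-k/2}))$. For $k=0$ this holds without removing anything. Since $1-2/p'\le\varepsilon$, the tent estimate bounds the integral by $C|I_\cR|\sum_{k\ge1}k^C2^{k\varepsilon}\min(\sigma,2^{-k/2})$.
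\end{proof}

\subsection{Decomposition Lemmas}
The first lemma is a multi-scale form of Chang's lemma. For a finite list $S$ of real numbers, let $[S]$ be the set of its linear combinations with coefficients $0,\pm1$.

\begin{lemma}\label{lem:chang}
Let $\cC$ be a region, $|h|\le1$, $\av h{\cC,1}\le\rho\le2$ and $0<\eta<1/2$. Put $d=\lceil C\eta^{-24}\log(10/\rho)\rceil$ and $R=e^{Cd}$. There are lists $S_I$, $I\in\cC$, which grow as $I$ decreases, such that:
\begin{enumerate}
\item[(a)] the intervals with $\#S_I\ge d$ cover a set of measure at most $\eta|I_\cC|$;
\item[(b)] $F_3$ has size $O(\eta\rho)$ on the set of $(u,\xi,v)$ lying over some $I\in\cC$ with $\#S_I<d$ and $\dist(-2\xi,[S_I])\ge2R/|I|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D=1/\eta$ and go through $\cC$ in order of decreasing length. While treating $I$, let $S_I$ be the list of frequencies selected so far at intervals $I'$ with $I\subset3DI'$. If $\#S_I<d$ and there are $\zeta$ and an interval $J\subset DI$ with
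\[
\dist(\zeta,[S_I])\ge R/|I|,\qquad\Big|\int_Jhe_{-\zeta}\Big|>\eta\rho|I|,
\]
select $\zeta$ at $I$ and repeat. When this stops, $S_I$ is final.

Let $(I_i,J_i,\zeta_i)$ be the selections and $\Sigma=\sum|I_i|$. Put $w_i=c_i\one_{J_i}e_{-\zeta_i}$, with $|c_i|=1$ and $\int hw_i>\eta\rho|I_i|$. For $a=c\eta^{11}$ consider the sum of Riesz products
\[
\mathsf R=\sum_{\iota^4=1}\prod_i\big(1+a\operatorname{Re}(\iota w_i)\big).
\]
An earlier $J_{i'}$ meets $J_i$ only if $\zeta_{i'}$ belongs to the list current at the $i$-th selection. So on $J_i$ the product of the earlier factors has at most $3^d$ terms, each a character with frequency in $[S_{I_i}]$ restricted to an interval. Hence the $i$-th factor changes the integral of a product by at most $3^d|I_i|/R$. This gives $\int_{DI_\cC}\mathsf R\lesssim D|I_\cC|+3^d\Sigma/R$. Pointwise,
\[
\frac a2\Big|\sum w_i\Big|\le a^2\sum\one_{J_i}+\log\mathsf R\le a^2\sum\one_{J_i}+\log(10/\rho)+\rho\mathsf R .
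\]
Integrate against $|h|$ over $DI_\cC$, using $\int_{DI}|h|\lesssim D^{10}\rho|I|$. We get
\[
a\eta\Sigma\lesssim a^2D^{10}\Sigma+D^{10}\log(10/\rho)|I_\cC|+3^d\Sigma/R ,
\]
and so $\Sigma\lesssim\eta^{-22}\log(10/\rho)|I_\cC|$. Since $\#S_I\le\sum_i\one_{3DI_i}$ on $I$, (a) follows.

For (b), fix a tent $T$. The $I\in\cC$ with $I\subset I_T$, $\#S_I<d$ and $\dist(-2\xi_T,[S_I])\ge R/|I|$ form a region, if there are any. All points of $T$ in the set of (b) lie over this region. For such $I$ and $J\subset D'I$ we have $|\int_Jhe_{2\xi_T}|\lesssim\eta\rho D'^{11}|I|$. This follows from the stopping rule if $D'\le D$, and from $\av h{I,1}\le\rho$ otherwise. Apply Lemma \ref{lem:size}(b).
\end{proof}

The second lemma freezes vectors of partial Fourier integrals. Given $\Delta>0$, put
\[
Vf=\Big(\sum_{k\in\Z}\big(V_3S_{[k\Delta,(k+1)\Delta]}f\big)^2\Big)^{1/2},\qquad V^*f=Vf+MVf.
\]
Theorem \ref{thm:osttw} gives $\|V^*f\|_2\lesssim\|f\|_2$. Let $\cG=-\cG\ni0$ be a finite set, with sumsets $j\cG$. Assume that the nonzero elements of $10\cG$ have modulus at least $10\Delta$. Norms of vectors are $\ell^2$ norms. Let $\cG'\subset5\cG$, and let $\varpi_i$ be intervals of length at most $3\Delta$ with the sets $\varpi_i+\cG'$ disjoint. Minkowski's inequality gives
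\begin{equation}\label{eq:mink}
\sum_i\big\|(S_{\varpi_i+\lambda}f(x))_{\lambda\in\cG'}\big\|^3\lesssim Vf(x)^3 .
\end{equation}

\begin{lemma}\label{lem:freeze}
Let $0<\eta<1$, $\bar\ell>0$ and $E\subset X$. For $x\in E$ let $\varpi(x)$ be an interval of length at most $\Delta$, and assume
\[
V^*f(x)\le1,\qquad\|(S_{\varpi(x)+\lambda}f(x))_{\lambda\in\cG}\|\ge\eta .
\]
Let $I(x)\ni x$ be the largest dyadic interval of length at most $\min(\bar\ell,c\eta/|\varpi(x)|)$.
\begin{enumerate}
\item[(a)] For $\xi\in\varpi(x)$, the vector $(e_{-\xi-\lambda}S_{\varpi(x)+\lambda}f)_{\lambda\in5\cG}$ has norm $O(1)$ and oscillation at most $\eta/10$ on $I(x)$.
\item[(b)] There is $E_*\subset E$ with $\sum_{x'\in E_*}\one_{I(x')}\lesssim\eta^{-12}$ such that each $x\in E$ is \emph{covered} by some $x'\in E_*$. This means that $I(x)\subset I(x')$ and, for some $\mu\in4\cG$, the interval $\varpi(x')+\mu$ meets $\varpi(x)$ and
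\[
\big\|(S_{\varpi(x)+\lambda}f(x)-S_{\varpi(x')+\mu+\lambda}f(x))_{\lambda\in\cG}\big\|\le\eta/4 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The vector in (a) has norm $O(Vf)$ and spectrum in $[-|\varpi(x)|,|\varpi(x)|]$. So on $I(x)$ its derivative is $O(|\varpi(x)|MVf(x))$, which proves (a). For the same reason, if $I(x)\subset I(x')$ and the two intervals in (b) meet, then the norm of the difference in (b) varies by at most $\eta/10$ as the point of evaluation moves in $I(x)$.

Select points successively, each time taking an uncovered $x$ with $|I(x)|$ maximal. It suffices to bound the overlap, since then only finitely many points of each length are selected. Let $x_1,\dots,x_n$ be selected in this order, with nested intervals, and write $\varpi_j=\varpi(x_j)$. We evaluate everything at $x_n$, which lies in all these intervals. There, by (a), $\|(S_{\varpi_j+\lambda}f)_{\lambda\in\cG}\|\ge\eta/2$ for all $j$.

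By \eqref{eq:mink}, a maximal set of indices $i$ with $\varpi_i+\cG$ disjoint has $O(\eta^{-3})$ elements. For each $j$ there are such an $i$ and $\mu_j\in2\cG$ for which $\varpi_j-\mu_j$ meets $\varpi_i$. Fix $i$. The vectors $(S_{\varpi_j-\mu_j+\lambda}f)_{\lambda\in3\cG}$ are increments of one curve, which has $3$-variation $O(1)$ by \eqref{eq:mink}. So they fall into $O(\eta^{-6})$ classes of diameter $\eta/10$. Within a class the intervals $\varpi_j-\mu_j$ are disjoint, for otherwise a later point would be covered by an earlier one. By \eqref{eq:mink} again, each class has $O(\eta^{-3})$ elements. Thus $n\lesssim\eta^{-12}$.
\end{proof}

\section{Generic Estimate for the bilinear form $\Lambda_\cR(f,g)$}\label{sec:generic}

Fix a smallest scale $\ell_*$. Let $\cD$ be the set of dyadic subintervals of $I_0$ of length at least $\ell_*$, and $\cD(J)=\{I\in\cD:I\subset J\}$. Let $|h|\le1$ on $X$. For a pair $(n,b)$ put
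\[
\sa^{n,b}_\ell(x,t)=h(x)e(-n(x)t)\one_{\ell\le b(x)},\qquad\Lambda^{n,b}_I(f,g)=\iint f(y)g(z)\,\sa^{n,b}_{|I|}(x,t)\,k_I(x,t)\,dx\,dt .
\]
We regard $\sa_\ell^{n,b}$ and $|h|$ as functions of $x\in\R$ by averaging over the second factor of $X$ and extending by zero. Given two pairs $(n^\pm,b^\pm)$, let $\sa_\ell$ and $\Lambda_I$ be the differences of the corresponding objects. Define $T_I$ by $\Lambda_I(f,g)=\int T_If\cdot g$. A set of intervals as a subscript denotes the sum over that set.

\begin{proposition}\label{prop:generic}
Let $(n^\pm,b^\pm)$ be structured of complexity $L\ge10\log(1/\delta)$. Assume that on $\{h\ne0\}$ there is a $\delta$-uniform $\omega$ containing both intervals $[n^\pm-1/b^\pm,n^\pm+1/b^\pm]$. Then for every region $\cR\subset\cD$ with top $I_0$,
\[
|\Lambda_\cR(f,g)|\lesssim L^C\delta^c\,\av f{\cR,2}\av g{\cR,2}.
\]
\end{proposition}

We keep these hypotheses in this section. We write $A\lessapprox B$ for $A\le CL^CB$, and put $K=e^L$, $p_0=2-1/L$. Operator norms are on $L^2$. Exchanging $f$ and $g$ replaces $n^\pm,\omega$ by $-n^\pm,-\omega$, and preserves the hypotheses up to a factor $2$ in $\delta$.

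\subsection{One structured pair, and one scale}
The first bound does not use uniformity.

\begin{lemma}\label{lem:log}
If $(n,b)$ is structured of complexity $L$, then for every region $\cR\subset\cD$,
\[
|\Lambda^{n,b}_\cR(f,g)|\lessapprox\big(\av h{I_\cR,1}+K^{-1}\big)|I_\cR|\av f{\cR,p_0}\av g{\cR,p_0}.
\]
Hence $\|T_\cB\|\lessapprox1$ if $\cB$ is a union of regions with disjoint tops.
\end{lemma}
\begin{proof}
Let $h_P=m^{-1}h\one_{E_P}$, as a function on $\R$. For each $P$, split $\{I\in\cR:|I|\le|I_P|\}$ according to the $\rho\in2^\Z$ for which $\max_{I'\supset I}\av{h_P}{I',1}\in(\rho/2,\rho]$, with $I'$ in the same family. This gives regions $\cC$, each labelled by some $P$ and some $\rho_\cC\le2$. For each $\rho$,
\[
\sum_{\rho_\cC=\rho}\rho|I_\cC|\lesssim\min\big(\av h{I_\cR,1},K\rho^{1/2}\big)|I_\cR| .
\]
The first bound is \eqref{eq:weak}, summed over $P$. For the second, the tops labelled $(P,\rho)$ are disjoint and lie within $C\rho^{-1/9}\min(|I_P|,|I_\cR|)$ of $I_P$. So each of the $K$ disjoint families of intervals $I_P$ gives tops of total length $O(\rho^{-2/9}|I_\cR|)$. It follows that
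\begin{equation}\label{eq:corona}
\sum_\cC\rho_\cC^{1-2/L}\log^C(10/\rho_\cC)|I_\cC|\lessapprox\big(\av h{I_\cR,1}+K^{-1}\big)|I_\cR| .
\end{equation}
On $\cC$, insert \eqref{eq:piece}. Apply \eqref{eq:packets} and Proposition \ref{prop:bht} to $f\phi^i$, $g\tilde\phi^i$ and $h_Pc_i/\|c_i\|_\infty$, with $\sigma=C\rho_\cC$. This proves the first claim, and Lemma \ref{lem:sum} gives the second.
\end{proof}

The second bound does not use structure. A \emph{one-scale form at $I\in\cD$} is $\iint f(y)g(z)\sa_{|I|}k\,dx\,dt$, where $k$ is measurable in $x$ and
\[
|\partial_t^jk(x,t)|\lesssim|I|^{-1-j}\big(1+(|x-c_I|+|t|)/|I|\big)^{-100},\qquad j\le4 .
\]

\begin{lemma}\label{lem:one}
A one-scale form at $I$ is $O(\delta^{1/2}|I|\av f{I,3/2}\av g{I,3/2})$. Hence a sum of such forms, over a family with Carleson constant $A$, has norm $O(A\delta^{1/2})$.
\end{lemma}
\begin{proof}
Restrict $x$ to a dyadic interval of length $|I|$, and $y$ smoothly to an interval of length $3|I|$. The decay of $k$ lets us sum over these blocks. Where $|\omega(x)|<\delta/|I|$ we have $b^\pm\ge|I|$ and $|\sa_{|I|}|\lesssim\delta|t|/|I|$. Elsewhere, expand $k$ in a Fourier series in $y$ and use \eqref{eq:unif}. So a block has norm $O(\delta)$ on $L^2\times L^2$. Its norm on $L^1\times L^1$ is $O(1/|I|)$. Interpolate, and then use \eqref{eq:carl}.
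\end{proof}

Let $\chi$ be smooth, supported in $[-1,1]$, and equal to $1$ on $[-\frac12,\frac12]$. For $J\in\cD$, let $T_J^\sharp$ have the kernel
\[
\one_J(x)\chi(t/|J|)\sum_{\ell_*\le\ell\le|J|}\psi_\ell(t)\sa_\ell(x,t).
\]
It acts on $L^2(3J)$. At each scale $\ell$, the difference $T_{\cD(J)}-T_J^\sharp$ is a sum of one-scale forms at the two end intervals of $J$ of length $\ell$. In particular $\|T_J^\sharp\|\lessapprox1$.

\subsection{Testing against a quadratic phase}
A \emph{progression of complexity $D$} is a set $\{k\cdot\beta:k\in\Z^D,\ |k|_\infty\le e^D\}$, where $\beta\in\R^D$.

\begin{lemma}\label{lem:test}
Let $D\ge L$ and let $\phi$ be a quadratic phase of rank at most $D$. Suppose that $\hat G$ is supported within $e^D/|J|$ of a progression of complexity $D$. Then
\[
\Big|\int T_J^\sharp f\cdot\phi G\Big|\lesssim D^C\delta^{1/28}\|f\|_2\|G\|_2 .
\]
\end{lemma}
\begin{proof}
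Rescale so that $J=[0,1)$. Assume that $\|f\|_2=\|G\|_2=1$ and that $f$ is supported in $3J$.

\emph{Step 1: removing the phase.} We may change $\phi G$ by $O(\delta)$ in $L^2(3J)$. We have $\|\hat G\|_1\le e^{CD^2}$. Discretizing the Fourier integral, with one more generator, we replace $G$ by a trigonometric polynomial with this bound on the sum of its coefficients. Write $\phi=\phi_{a_0}$ with rank $d$ and all $|\theta_i|\ge1/100$. Let $\gamma$ be a product of $d$ smooth $1$-periodic cutoffs, vanishing within $e^{-C'D^2}$ of $\Z$ and equal to $1$ at twice that distance. For $C'$ large we may replace $\phi G$ by
\[
g(z)=\phi_{a_0}(z)\gamma(\theta z+a_0)G(z),\qquad\|g\|_{L^2(3J)}\le2 .
\]
Up to the factor $\int\gamma\ge1/2$, $f$ is the average over $a\in[0,1]^d$ of $f(y)\gamma(a-\theta y)$. So we fix $a$ and put
\[
f_1(y)=f(y)\phi_a(-y),\qquad\tilde\gamma(y)=\overline{\phi_a(-y)}\gamma(a-\theta y),\qquad w(x,t)=\tilde\gamma(y)g(z).
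\]
The function integrated against the kernel is now $f_1(y)w(x,t)$.

Fix $x$. The vector $\mathbf M=\lfloor\theta z+a_0\rfloor-\lfloor a-\theta y\rfloor$ equals $\mathbf M_0(x)+j$ for some $j\in\{0,1\}^d$. It depends only on $\theta z$ modulo $\Z^d$, and jumps only where a cutoff vanishes. In \eqref{eq:polar} we may replace $\kappa(x,\mathbf M)$ by $\kappa'=\{\kappa(x,\mathbf M_0)\}+\sum_ij_i\{\kappa(0,\mathbf e_i)\}$, where $\mathbf e_i$ are the unit vectors. Substitute $\mathbf m=\theta z+a_0-\{\theta z+a_0\}$. This gives
\[
w(x,t)=e(n_0(x)z)\,G(z)\sum_{j\in\{0,1\}^d}e((j\cdot\beta^0)z)\,\Gamma_{x,j}(\theta z),
\]
where $\beta^0\in\R^d$ does not depend on $x$. Each $\Gamma_{x,j}$ is a product of $d$ periodic functions with $C^2$ norms at most $e^{CD^2}$. Expanding them in Fourier series, we obtain
\begin{equation}\label{eq:w}
w(x,t)=e(-n_0(x)t)\sum_{|k|_\infty\le A}w_k(x)e(-(k\cdot\beta)t)+\text{error},\qquad\sum_k|w_k(x)|+\|g\|_\infty\le A=e^{D^C}.
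\end{equation}
Here $\beta\in\R^{D'}$, $D'=O(D)$, does not depend on $x$. The error is an exponential sum in $t$ with coefficient sum at most $\delta$.

\emph{Step 2: separating the frequencies.} Let $B=(AD'/\delta)^{CD'}$. Call $\ell$ \emph{critical} if $\ell\ge1/B$, or if $B^{-2}\le\ell|k\cdot\beta|\le B^2$ for some $|k|_\infty\le10A$. Any $D'+1$ such vectors $k$ satisfy a nontrivial integer relation with coefficients at most $(10AD')^{D'}$. So the nonzero values $|k\cdot\beta|$ are covered by $D'$ intervals of the form $[\lambda,B\lambda]$. Hence there are at most $D^C$ critical scales, and by Lemma \ref{lem:one} each contributes $O(\delta^{1/2})$.

The other scales form at most $D^C$ ranges $\ell_0<\ell\le\ell_1$. Fix one. Since $\ell_1<1/B$, we may drop $\chi(t)$ with an error $O(\delta)$. For $|k|_\infty\le10A$, either $|k\cdot\beta|<B^{-2}/\ell_1$ or $|k\cdot\beta|>B^2/(2\ell_0)$. Let $\beta'$ be the projection of $\beta$ orthogonal to all $k$ of the first kind. Independent integer vectors have Gram determinant at least $1$, so $|\beta-\beta'|\le B^{-1}/\ell_1$. Put $\cG=\{k\cdot\beta':|k|_\infty\le A\}$. The nonzero elements of $10\cG$ have modulus at least $B/\ell_0$. Collecting terms in \eqref{eq:w},
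\begin{equation}\label{eq:w2}
w(x,t)=e(-n_0(x)t)\sum_{\lambda\in\cG}w_\lambda(x)e(-\lambda t)+O(\delta),\qquad|t|\le\ell_1 .
\end{equation}
By Ingham's inequality, $\|w(x)\|^2:=\sum_\lambda|w_\lambda(x)|^2\lesssim1+\E_{[x-\ell_1,x+\ell_1]}|g|^2$.

In the operator, replacing $\beta$ by $\beta'$ costs $O(\delta Mf_1(x))$, and the error in \eqref{eq:w} costs $O(\delta V_3f_1(x))$. By \eqref{eq:theta}, what remains is the integral over $\{x\in J:h(x)\ne0\}$ of
\[
\Big|\sum_{\lambda\in\cG}w_\lambda(x)\int\hat f_1(\xi)e(\xi x)\,(\mathfrak m_x^{\ell_1}-\mathfrak m_x^{\ell_0})(\xi-n_0(x)-\lambda)\,d\xi\Big|,
\]
where $\mathfrak m_x^\ell(\tau)=\sum_\pm\pm\Theta\big(\min(\ell,b^\pm(x))(n^\pm(x)-\tau)\big)$.

\emph{Step 3: reduction to intervals.} The function $\mathfrak m_x^\ell$ is supported within $1/\ell$ of $\omega(x)$, and has total variation $O(\min(1,\ell|\omega(x)|))$. Also, $\mathfrak m_x^{\ell_1}-\mathfrak m_x^{\ell_0}$ is a sum of two functions of variation $O(1)$, supported within $1/\ell_0$ of $n^\pm(x)$. Let $\eta=\delta^{1/28}$, and define $V$ with $\Delta=4/\ell_0$.

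If $|\omega(x)|\ge\eta/\ell_0$, use the second description and put $\bar\ell=\ell_0$. Otherwise $\mathfrak m_x^{\ell_0}$ contributes $O(\eta\|w(x)\|Vf_1(x))$, by \eqref{eq:mink}. So does $\mathfrak m_x^{\ell_1}$, unless $|\omega(x)|\ge\eta/\ell_1$; in that case put $\bar\ell=\ell_1$. For each of the two values of $\bar\ell$, it remains to integrate
\[
\mathsf S(x)=\sup_\varpi\Big|\sum_\lambda w_\lambda(x)S_{\varpi+\lambda}f_1(x)\Big|\lesssim\|w(x)\|Vf_1(x)
\]
over a set where $h\ne0$ and $|\omega(x)|\ge\eta/\bar\ell$. Here $|\varpi|\le\Delta$, and $\varpi-n_0(x)$ is contained in the $1/\bar\ell$-neighborhood of $\omega(x)$.

\emph{Step 4: the gain.} Fix a dyadic $I_1\subset J$ of length $\ell_1$. Put $\alpha_1^2=\E_{I_1}(V^*f_1)^2$ and $\alpha_2^2=1+\E_{3I_1}|g|^2$. Let $E$ be the part of our set in $I_1$ where $V^*f_1\le\alpha_1/\eta$ and $\mathsf S>\eta\alpha_1\alpha_2$. The rest of $I_1$ contributes $O(\eta\alpha_1\alpha_2|I_1|)$. For $x\in E$ choose an interval $\varpi(x)$ witnessing the last inequality. Apply Lemma \ref{lem:freeze} to $\eta f_1/\alpha_1$, with $c\eta^2$ in place of $\eta$.

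Fix $x'\in E_*$, $I=I(x')$ and $\xi\in\varpi(x')$. Let
\[
f_2(y)=\sum_{\lambda\in5\cG}S_{\varpi(x')+\lambda}f_1(x')\,e((\xi+\lambda)(y-x')).
\]
Let $\chi_I$ be a smooth bump with integral $1$ supported in $I$. Since $|I|\gtrsim\eta^2\ell_0$, the frequencies in $5\cG$ are $1/(\delta|I|)$-separated. In particular $\|f_2\tilde\gamma\chi_I\|_2\lesssim|I|^{-1/2}\alpha_1/\eta$.

Suppose $x$ is covered by $x'$ with shift $\mu$, and put $\xi_x=\xi+\mu-n_0(x)$. By \eqref{eq:w2} and the separation,
\[
W(f_2\tilde\gamma\chi_I,g\one_{3I})(x,\xi_x)=\sum_{\lambda\in\cG}w_\lambda(x)S_{\varpi(x')+\mu+\lambda}f_1(x')e((\xi+\mu+\lambda)(x-x'))+O(\delta\alpha_1\alpha_2/\eta).
\]
By both parts of Lemma \ref{lem:freeze}, this has modulus at least $\eta\alpha_1\alpha_2/2$. Moreover $\dist(\xi_x,\omega(x))\le|\varpi(x')|+1/\bar\ell\le2/|I|$. Since $|\varpi(x)|\le3|\omega(x)|/\eta$, we also have $|I|\ge|I(x)|\gtrsim\eta^3/|\omega(x)|$. So \eqref{eq:unif} applies, and the set of points covered by $x'$ has measure
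\[
\lesssim\delta\eta^{-2}\alpha_2^{-1}|I|^{1/2}\|g\|_{L^2(3I)}\lesssim\delta\eta^{-2}\alpha_2^{-1}\int_IM_2(g\one_{3I_1}).
\]
The intervals $I(x')$ have overlap $O(\eta^{-24})$, so Kolmogorov's inequality gives $|E|\lesssim\delta\eta^{-26}|I_1|$. On $E$ we have $\mathsf S\lesssim\alpha_1\alpha_2/\eta$, so $E$ also contributes $O(\eta\alpha_1\alpha_2|I_1|)$. Finally, $\sum_{I_1}\alpha_1\alpha_2|I_1|\lesssim1$.
\end{proof}

\subsection{Orthogonality between large and small scales}
\begin{lemma}\label{lem:orth}
Let $\cL=\bigcup_J\cD(J)$ for disjoint $J\in\cD$. Let $\cB\subset\cD\setminus\cL$ be a union of regions with disjoint tops. Then $\|T_\cL^*T_\cB\|+\|T_\cL T_\cB^*\|\lessapprox\delta^c$.
\end{lemma}
\begin{proof}
By symmetry it suffices to estimate $\Lambda_\cB(f,\overline{T_\cL f'})$. Let $J'$ run over the maximal members of $\cD$ with $9J'$ inside some $J$. The intervals $5J'$ have bounded overlap. For $I\in\cB$, the weight $\ci_I$ is comparable to a constant on each $5J'$. The difference $T_\cL-\sum T_{J'}^\sharp$ is a sum of one-scale forms over a family with Carleson constant $O(1)$. By Lemmas \ref{lem:log} and \ref{lem:one}, we may therefore replace $\overline{T_\cL f'}$ by $g=\sum g_{J'}$, where $g_{J'}=\overline{T_{J'}^\sharp f'}$.

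Put $H=\sum\one_{J'}|J'|^{-1/2}\|f'\|_{L^2(3J')}$, so that $\|H\|_2\lesssim\|f'\|_2$. H\"older's inequality gives, for $I\in\cB$,
\begin{equation}\label{eq:H}
\Big\langle\sum w_{J'}\Big\rangle_{I,p_0}\lesssim\av H{I,p_0}\quad\text{if }\operatorname{supp}w_{J'}\subset4J'\text{ and }\|w_{J'}\|_2\le\|f'\|_{L^2(3J')}.
\end{equation}
By Lemma \ref{lem:sum}, it suffices to prove $|\Lambda_\cR(f,g)|\lessapprox\delta^c|I_\cR|$ for a region $\cR\subset\cB$ with $\av f{\cR,p_0}=\av H{\cR,p_0}=1$.

Treat the two structured pairs separately, and decompose as in Lemma \ref{lem:log}. Fix a region $\cC$ with labels $P,\rho$, and a term $i$ of \eqref{eq:piece}. Let $F_1,F_2,F_3$ correspond to $f\phi^i$, $g\tilde\phi^i$ and $h_Pc_i/\|c_i\|_\infty$. By \eqref{eq:corona} it is enough to prove
\begin{equation}\label{eq:goal}
\int_{\text{over }\cC}|F_1F_2F_3|\lessapprox\delta^c\,\Omega,\qquad\Omega:=\rho^{1-2/L}\log^C(10/\rho)|I_\cC| .
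\end{equation}
Apply Lemma \ref{lem:chang} with $\eta=\delta^{c_1}$, where $c_1$ is small. We have $\av g{\cC,p_0}\lessapprox1$ by \eqref{eq:H}. So Proposition \ref{prop:bht} bounds the contributions of the intervals in (a) and of the set in (b) by $\lessapprox\eta^{1/2}\Omega$.

Group the intervals with $\#S_I<d$ into maximal regions on which $S_I$ is constant. Their tops have total length at most $d|I_\cC|$. Fix one of them, with list $S$, and let $\Xi=\frac12[S]$. We are left with the points for which $\dist(\xi,\Xi)\le R/|I|$. Let $\epsilon=\delta R^{-3}$, and define a measure $\nu_{J'}$ by
\[
\hat\nu_{J'}(\xi)=\prod_{\lambda\in\Xi}\Big(1-\operatorname{sinc}^2\frac{\epsilon|J'|(\xi-\lambda)}{\#\Xi}\Big),\qquad\operatorname{sinc}x=\frac{\sin\pi x}{\pi x}.
\]
It is supported in $[-\epsilon|J'|,\epsilon|J'|]$. We have $0\le\hat\nu_{J'}\le1$, and $\hat\nu_{J'}=0$ on $\Xi$. With $D=\lceil C(d+L)\rceil$, we have $1-\hat\nu_{J'}\le\delta$ at distance more than $e^D/|J'|$ from $\Xi$. Put $w_{J'}=g_{J'}\tilde\phi^i$. Since $\Xi$ lies in a progression of complexity $D$, Lemma \ref{lem:test} and duality give
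\[
\|w_{J'}-\nu_{J'}*w_{J'}\|_2\lesssim D^C\delta^{1/28}\|f'\|_{L^2(3J')}.
\]
Use \eqref{eq:H} and Proposition \ref{prop:bht}, and sum over the regions. The functions $\sum(w_{J'}-\nu_{J'}*w_{J'})$ contribute $\lessapprox\eta^{-C}\delta^{1/28}\Omega$. This is acceptable if $c_1$ is small enough.

It remains to treat $\sum\nu_{J'}*w_{J'}$. For $\lambda\in\Xi$, Bernstein's inequality gives $|\hat\nu_{J'}(\lambda+\xi)|\lesssim\epsilon|J'||\xi|$. So $\nu_{J'}*(e_\lambda\phi)=e_\lambda(\mu*\phi')$, where $\mu$ is supported in $[-\epsilon|J'|,\epsilon|J'|]$ and $|\hat\mu|\lesssim\epsilon|J'|$. Move the even measure $\nu_{J'}$ onto the wave packet, and take for $\lambda$ the element of $\Xi$ nearest to its frequency. At the remaining points over $I$, the corresponding part of $F_2$ is then
\[
\lessapprox\frac{\epsilon R}{|I|}\sum_{J'}\frac{|J'|}{|I|}\int_{J'}H\ci_I^{\,3}.
\]
These points have measure $O(3^dR|I|)$, and $|F_1F_3|\lesssim\rho$. If $I\in\cB$ and $|I|<|J'|$, then $\dist(I,J')\ge|J'|$. Hence $\sum_{I\in\cC}\frac{|J'|}{|I|}\ci_I^{\,3}\lesssim\ci_{I_\cC}$ on $J'$. The total contribution is $\lessapprox\delta\rho\int H\ci_{I_\cC}\lesssim\delta\Omega$, which proves \eqref{eq:goal}.
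\end{proof}

\subsection{Generations}
\begin{lemma}\label{lem:gen}
There is a function $\operatorname{gen}:\cD\to\{0,1,\dots,\lceil e^{L^C}\rceil\}\cup\{\infty\}$, nondecreasing as $I$ decreases, with two properties. The intervals of infinite generation cover a set of measure $O(\delta)$. For finite $j$ and any region $\cR\subset\cD$ with top $I_0$, the set $\cB_j=\{I\in\cR:\operatorname{gen}I=j\}$ satisfies $\|T_{\cB_j}\|\lessapprox\delta^{1/2}$.
\end{lemma}
\begin{proof}
Delete the terms $i>\delta^{-L}$ from \eqref{eq:piece}. This changes $\sa_\ell$ by $O(\delta)$, so Lemma \ref{lem:one} still holds. By the proof of Lemma \ref{lem:log}, it changes $T_{\cB_j}$ by $\lessapprox\delta$ in norm. Now
\[
\sa_\ell(x,t)=\sum_{\alpha:\,|I_\alpha|\ge\ell}h_\alpha(x)\phi^\alpha(y)\tilde\phi^\alpha(z),\qquad|h_\alpha|\le10\cdot\one_{I_\alpha},\qquad\sum_\alpha\one_{I_\alpha}\le K_1:=2K\delta^{-L}.
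\]

\emph{First stopping time.} Let $\tau=K_1^{-2}$. For each $\alpha$, descend through the $I\in\cD$ inside $I_\alpha$, carrying a trigonometric polynomial $H_\alpha$ which is initially $0$. While $|\E_I(h_\alpha-H_\alpha)e_{-\xi}|>\tau$ for some $\xi$, add to $H_\alpha$ a suitable unimodular multiple of $\tau e_\xi$. This lowers $\int_I|h_\alpha-H_\alpha|^2$ by at least $\tau^2|I|$. Let $N_1(I)$ be the number of $\alpha$ with $I_\alpha\supset I$, plus the number of additions made at $I$ and its ancestors. Then $\int\sup_{I\ni x}N_1(I)\,dx\lesssim K_1^5$. Give infinite generation to the intervals with $N_1>K_2:=K_1^6$. On a region where $N_1$ is constant and at most $K_2$, we have
\[
\sum_{\alpha:\,I_\alpha\supset I}H_\alpha(x)\phi^\alpha(y)\tilde\phi^\alpha(z)=\Phi(y)\cdot\Psi(z),
\]
because $x=(y+z)/2$. Here $\Phi,\Psi$ are fixed vectors with at most $K_2$ entries, each bounded by $1$.

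\emph{Second stopping time.} On each maximal such region, follow the martingale $(\E_I\Phi\Phi^*,\E_I\Psi\Psi^*)$ from the top. Stop and restart whenever it has moved by more than $K_2^{-4}$ in Hilbert--Schmidt norm. Let $N_2(I)$ count all stops at $I$ and its ancestors. By orthogonality of martingale differences, $\int\sup_{I\ni x}N_2(I)\,dx\lesssim K_2^{11}$. Give infinite generation to the intervals with $N_2>K_2^{12}$. Elsewhere put $\operatorname{gen}=N_1+N_2$.

\emph{The estimate.} The set $\cB_j$ is a union of regions $\cB$ with disjoint tops; $Y_I$ and $d_I$ refer to these. Call $I$ \emph{interior} if $d_I>C\log^3K_2$. The other intervals have Carleson constant $\lessapprox1$, so Lemma \ref{lem:one} applies to them. For interior $I$, on the set where $x$, $y$ or $z$ is outside $Y_I$, we have
\[
|k_I|\lesssim K_2^{-10}(1+d_I)^{-2}|I|^{-1}\ci_I(y)\ci_I(z).
\]
By \eqref{eq:carl}, we may alter the symbol there by $O(K_2^2)$. For $x\in Y_I$,
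\begin{equation}\label{eq:split}
\sa_{|I|}=\Phi(y)\cdot\Psi(z)+\sum_{\alpha:\,I_\alpha\supset I_\cB}h'_\alpha(x)\phi^\alpha(y)\tilde\phi^\alpha(z),\qquad h_\alpha'=h_\alpha-H_\alpha,\quad|h'_\alpha|\le K_2 .
\end{equation}

For an interval $J\subset I\in\cB$ and any $\xi$, we have $|\int_Jh'_\alpha e_{-\xi}|\lessapprox\tau|I|$. To see this, replace $\one_J$ by its partial Fourier sum of order $K_2^4$ on $I$, whose coefficients have sum $O(\log K_2)$. So Lemma \ref{lem:size}(b) shows that $h'_\alpha$ has size $\lessapprox\tau$ over the interior intervals. Apply Proposition \ref{prop:bht} to $h_\alpha'/K_2$, with $\varepsilon=1/\log K_2$, and then Lemma \ref{lem:sum}. The sum in \eqref{eq:split} contributes an operator of norm $\lessapprox K_1\tau\le\delta$.

For the first term, put $\Gamma=\E_{I_\cB}\Phi\Phi^*+K_2^{-4}$ and $\tilde\Phi=\Gamma^{-1/2}\Phi$. Define $\Gamma'$ and $\tilde\Psi$ from $\Psi$ in the same way. Then $\Phi\cdot\Psi=\tilde\Phi\cdot\mathsf C\tilde\Psi$, with $\mathsf C=(\Gamma^{1/2})^t\Gamma'^{1/2}$. Up to $O(1/K_2)$, the norm of $\mathsf C$ equals
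\[
\sup\big\{|\E_{I_\cB}(f\Phi)\cdot\E_{I_\cB}(g\Psi)|:\ \E_{I_\cB}|f|^2,\ \E_{I_\cB}|g|^2\le1\big\}.
\]
Use \eqref{eq:split} with $I=I_\cB$. The term $\sa_{|I|}$ gives $O(\delta^{1/2})$ by Lemma \ref{lem:one}, and each $h_\alpha'$ gives $O(\tau)$ by Plancherel's theorem. So $\|\mathsf C\|\lesssim\delta^{1/2}$.

By the second stopping rule, $\E_I\tilde\Phi\tilde\Phi^*\le1$ for $I\in\cB$. Hence $\|\int_{J'}f\tilde\Phi\|\le(2|J|)^{1/2}\|f\|_{L^2(J)}$ for subintervals $J'$ of a leaf $J$, and likewise for $g\tilde\Psi$. Fourier inversion of the factor $\varphi_{u,v}(x)$ writes $k_I$ as an average of products $|I|\phi_I(y)\tilde\phi_I(z)$ of bumps of mean zero. Restrict $y,z$ to $Y_I$, and apply Cauchy--Schwarz and Lemma \ref{lem:size}(a). The region $\cB$ contributes $O(\delta^{1/2}\|f\|_{L^2(I_\cB)}\|g\|_{L^2(I_\cB)})$, and we sum over the disjoint tops.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
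For operators $A,B$ on a Hilbert space,
\begin{equation}\label{eq:cs}
\|A+B\|^2\le\max(\|A\|,\|B\|)^2+2\|B^*A\|+\|BA^*\| .
\end{equation}
Indeed, $A^*A+B^*B$ has the same norm as the block matrix $\left(\begin{smallmatrix}AA^*&AB^*\\BA^*&BB^*\end{smallmatrix}\right)$.

Let $\cL_j$ be the set of $I\in\cD$ with $\operatorname{gen}I\ge j$ or $I\notin\cR$. It has the form required in Lemma \ref{lem:orth}. If $A=\sum_{j_0\le j<j_1}T_{\cB_j}$ and $B=\sum_{j_1\le j<j_2}T_{\cB_j}=T_{\cL_{j_1}}-T_{\cL_{j_2}}$, the last two terms in \eqref{eq:cs} are therefore $\lessapprox\delta^c$. Bisect the range of finite generations $O(L^C)$ times. By Lemma \ref{lem:gen}, $\|\sum_{j<\infty}T_{\cB_j}\|\lessapprox\delta^c$.

For the finite generations, this treats the parts of $f$ and $g$ in $9I_0$. If $y$ or $z$ is outside $9I_0$ then $|t|\ge3$. There $k_I$ agrees with $|I|$ times a one-scale kernel, and Lemma \ref{lem:one} gives $O(\delta^{1/2})$ in total. The intervals of infinite generation form regions whose tops have total length $O(\delta)$, and Lemma \ref{lem:log} applies to them.
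\end{proof}

\section{Local Estimates}\label{sec:local}

For a region $\cR$ put
\[
\cH(x,N)=\sum_{I\in\cR}\int f(y)g(z)e(-Nt)k_I(x,t)\,dt,\qquad
\cH_m(x)=\sup\frac1m\sum_{i=1}^m|\cH(x,N_i^+)-\cH(x,N_i^-)|,
\]
where the supremum is over disjoint intervals $(N_i^-,N_i^+)$.

\begin{proposition}\label{prop:local}
There is an absolute $c>0$ such that for $1<q_0<\infty$,
\[
\int\cH_m|h|\lesssim_{q_0}m^{-c/q_0}|I_\cR|\av f{\cR,2}\av g{\cR,2}\av h{I_\cR,q_0'} .
\]
\end{proposition}
\begin{proof}
Assume that $I_\cR=I_0$ and $\av f{\cR,2}=\av g{\cR,2}=1$. Let $\cH(x,N,b)$ be the part of $\cH(x,N)$ with $|I|\le b$.

\emph{Step 1: the supremum.} Let $N$ be a bounded function on $3I_0$, and apply Proposition \ref{prop:approx}. Put $\cE_\delta^*=\bigcup_{\delta'\le\delta}\cE_{\delta'}$, which has measure at most $2\delta$. Proposition \ref{prop:generic} applies to the pairs with parameters $\delta'/2$ and $\delta'$, with $\omega=[N-\varrho_{\delta'},N+\varrho_{\delta'}]$. Summing over $\delta'\le\delta$,
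\begin{equation}\label{eq:chain}
\int_{3I_0\setminus\cE_\delta^*}|\cH(x,N(x))-\cH(x,n_\delta(x),b_\delta(x))|\,dx\lesssim\delta^c .
\end{equation}
The remainder of this telescoping sum tends to $0$, because $\cR$ is finite and Lemma \ref{lem:one} applies to the pairs $(N,\infty)$ and $(n_{\delta'},b_{\delta'})$.

Let $L=\log^C(1/\delta)$, and let $E\subset3I_0$ be the set where $|\cH(x,n_\delta,b_\delta)|>\lambda$. Lemma \ref{lem:log} gives $\lambda|E|\le CL^C(|E|+e^{-L})$. So $|E|\le\delta$ when $\lambda=2CL^C$. Combining this with \eqref{eq:chain}, we see that $\cH^*=\sup_N|\cH(\cdot,N)|$ satisfies
\[
|\{x\in3I_0:\cH^*(x)>\log^C(1/\delta)\}|\lesssim\delta^c .
\]
Outside $3I_0$, Cauchy--Schwarz shows that $\cH^*$ decays faster than any power of $\ci_{I_0}$. Thus $\ci_{I_0}^{-2}\cH^*$ is bounded in every $L^{q}$, $1\le q<\infty$.

\emph{Step 2: the gain in $m$.} We claim that $\int\cH_m\lesssim m^{-c}$. Since $\cH_m\le2\cH^*$, we may assume that $m$ is large. By Plancherel's theorem and the Sobolev inequality, the $2$-variation in $N$ of the term $I$ of $\cH$ is
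\[
\lesssim\Big(|I|\int|f(y)g(z)k_I(x,t)|^2(1+t^2/|I|^2)\,dt\Big)^{1/2}.
\]
The integral of this over $\R\setminus3I_0$ is $O(|I|^2)$. So that set contributes $O(m^{-1/2})$.

On $3I_0$ choose bounded measurable endpoints $N_i^\pm(x)$. The function $(x,i)\mapsto[N_i^-(x),N_i^+(x)]$ is $Cm^{-1/3}$-uniform on $X$. Indeed, for fixed $x$, a frequency cell of length $1/|I|$ lies within $1/|I|$ of only $O(m^{1/3})$ of those intervals whose length is at least $m^{-1/3}/|I|$. Also
\[
\sum_{\text{cells}}\sup_{\xi\in\text{cell}}|W(f',g')(x,\xi)|^2\lesssim|I|\int|f'(y)g'(z)|^2dt
\]
for test functions $f',g'$ as in \eqref{eq:unif}. Cauchy--Schwarz in $i$ and in $x$ gives the uniformity.

Approximate each of the $2m$ endpoints as in Step 1, with $\delta\sim m^{-2}$. The exceptional sets have total measure $O(1/m)$, so they contribute $O(m^{-1/2})$. Elsewhere, \eqref{eq:chain} lets us replace the endpoints by their approximations. These form two structured pairs on $X$, of complexity $\log^Cm$. The union of $[N_i^-,N_i^+]$ and the two intervals $[N_i^\pm-\varrho_\delta,N_i^\pm+\varrho_\delta]$ is $Cm^{-1/3}$-uniform. So Proposition \ref{prop:generic} proves the claim.

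\emph{Step 3.} By Cauchy--Schwarz,
\[
\int(\cH_m/\ci_{I_0})^{q_0}\le\Big(\int\cH_m\Big)^{1/2}\Big(\int(2\cH^*)^{2q_0-1}\ci_{I_0}^{-2q_0}\Big)^{1/2}\lesssim_{q_0}m^{-c/2}.
\]
H\"older's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Note that $1<s<\infty$, and take $q_0=2s$, so that $q_0'<s'$. Choose measurable disjoint intervals $(N_i^-(x),N_i^+(x))$, unimodular functions $c_i(x)$, and $h\in L^{s'}$. Let
\[
a_I=\frac1m\sum_{i=1}^m\iint f(y)g(z)h(x)c_i(x)\big(e(-N_i^+(x)t)-e(-N_i^-(x)t)\big)k_I(x,t)\,dx\,dt .
\]
Apply Proposition \ref{prop:local} and Lemma \ref{lem:sum} below each dyadic interval of length $\ell$. We obtain
\[
\Big|\sum_{1/\ell\le|I|\le\ell}a_I\Big|\lesssim m^{-c/q_0}\int M_2f\,M_2g\,M_{q_0'}h\lesssim m^{-c/(2s)}\|f\|_p\|g\|_q\|h\|_{s'},
\]
since $p,q>2$. By \eqref{eq:theta}, for all $x$ and $N^-<N^+$,
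\[
\sum_{1/\ell\le\ell'\le\ell}\int f(y)g(z)\big(e(-N^+t)-e(-N^-t)\big)\psi_{\ell'}(t)\,dt\longrightarrow2\,\Pi_{[N^-,N^+]}(f,g)(x)
\]
as $\ell\to\infty$. Duality and Fatou's lemma give the proposition with $c_0=c/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A_m(x)$ be the supremum in Proposition \ref{prop:main}. For any disjoint family, the $m$-th largest of the numbers $|\Pi_{\omega_k}(f,g)(x)|$ is at most $A_m(x)$. Hence $\mathcal V_r(f,g)\le\sum_{j\ge0}2^{j/r}A_{2^j}$. This series converges in $L^s$, with the required bound, when $r\ge2s/c_0$.
\end{proof}

\section{An application to rough symbols and pointwise convergence}\label{sec:appl}

Coifman, Rubio de Francia and Semmes \cite{CRS} used the linear inequality to treat multipliers of finite $\rho$-variation. Theorem \ref{thm:main} gives a bilinear result of this type, in which the symbol may also depend on $x$ in an arbitrary measurable way.

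\begin{proposition}
Let $2<p,q<\infty$ and $\frac1p+\frac1q=\frac1s$.
\begin{enumerate}
\item[(a)] Let $1\le\rho<(C_0s)'$. Let $a(x,\tau)$ be measurable, and suppose that for each $x$ the supremum and the $\rho$-variation of $a(x,\cdot)$ are at most $1$. Then the bilinear operator with symbol $a(x,\xi-\eta)$ maps $L^p\times L^q$ into $L^s$.
\item[(b)] Let $f\in L^p$ and $g\in L^q$. For almost every $x$, the principal value $\mathrm{p.v.}\int f(x+t)g(x-t)e^{iNt}dt/t$ exists for all $N\in\R$ simultaneously, and
\[
\lim_{N\to\infty}\int f(x+t)g(x-t)\frac{\sin Nt}{\pi t}\,dt=f(x)g(x).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For Schwartz functions, the operator in (a) is the Stieltjes integral of $a(x,\tau)$ against $\tau\mapsto\Pi_{(-\infty,\tau]}(f,g)(x)$. With $r=C_0s$ we have $\frac1\rho+\frac1r>1$, so Young's inequality \cite{Yo} bounds it by a constant times $\mathcal V_r(f,g)(x)$.

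The Fourier transform of $e^{iNt}\one_{|t|>\epsilon}/t$ has bounded $\rho$-variation for every $\rho>1$, uniformly in $N$ and $\epsilon$. So (a) bounds the supremum of the truncated integrals over both parameters. The assertions of (b) hold for Schwartz functions, with convergence in $\epsilon$ locally uniform in $N$. They extend to $L^p\times L^q$ by density.
\end{proof}

\end{document}
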